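\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\sD}{{\mathcal D}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sQ}{{\mathcal Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\sHom}{{\mathcal{H}om}}
\newcommand{\et}{{\text{\rm\'et}}}
\newcommand{\rp}{{\rm rp}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
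\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\HH}{HH}

\begin{document}
\title[Duality for singular arithmetic schemes]
{Duality for $p$-adic {\'e}tale motivic cohomology of singular arithmetic schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\emph{Abstract.}
We establish a duality for the $p$-adic {\'e}tale motivic cohomology, in all
weights, of every separated scheme of finite type over $\Z$. The scheme may be
singular, non-reduced, non-proper and of mixed characteristic. This is part of a
Verdier duality on a category which contains the motivic complexes, the
constructible sheaves away from $p$ and the coherent sheaves at $p$. It extends
theorems of Kato, Jannsen-Saito-Zhao and Gupta-Krishna. We show that the motivic
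complexes are dual to one another on a regular scheme, and that this property
forces regularity at the points of characteristic $p$. We deduce that $p$-adic
nearby cycles commute with duality, with no hypothesis on the reduction.
\end{quote}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:Intro}
The aim of this paper is to extend the duality for $p$-adic {\'e}tale motivic
cohomology from open subsets of smooth projective varieties over finite fields to
all separated schemes of finite type over $\Z$. We call the latter
\emph{arithmetic schemes}. We fix a prime $p$ and an integer $m \ge 1$, and let
$\Lambda = \Z/p^m$.

\subsection{The duality theorem}
Let $X$ be a smooth projective variety of dimension $d$ over a finite field $k$ of
characteristic $p$, and let $U$ be the complement of an effective Cartier divisor
$D$. Gupta and Krishna \cite[Theorem~1.1]{GK} constructed a semi-perfect pairing
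\begin{equation}\label{eqn:GK}
H^i_\et(U, W_m\Omega^r_{U,\log}) \times
{\varprojlim}_n H^{d+1-i}_\et(X, W_m\Omega^{d-r}_{(X,nD),\log}) \to \Lambda.
\end{equation}
They showed that it is perfect when $(i,r) = (1,0)$, the support of $D$ has simple
normal crossings and $(d,k) \neq (2,\F_2)$. Their theorem generalizes those of
Milne \cite{Milne-Zeta} for $D = \emptyset$ and of Jannsen-Saito-Zhao \cite{JSZ}
for normal crossing divisors. In the normal crossing case, Ren-R{\"u}lling
\cite{RR} and Krishna-Majumder \cite{KM} have since refined it to a fixed modulus.

Outside of this setting, there are results of three kinds. In weight zero, and for
constructible sheaves, arbitrary singularities are allowed by the work of Geisser
\cite{Geisser} and Jannsen-Saito-Sato \cite{JSS}. In characteristic $p$, Kato
\cite{Kato-1}, \cite{Kato-2} found a duality on the relatively perfect site which
applies to singular schemes and commutes with proper direct images. In mixed
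characteristic, Sato \cite{Sato} treated all weights on proper semistable schemes,
and Yamamoto \cite{Yamamoto} added a modulus. There are also the duality of
Bhatt-Lurie for $F$-gauges over $\Z_p$ (see \cite[Chapter~6]{Bhatt}) and the
Poincar{\'e} dualities of Tang \cite{Tang} and Kipp \cite{Kipp} for smooth
morphisms of $p$-adic formal schemes.

We shall treat all weights and all arithmetic schemes at once. As {\'e}tale motivic
complexes, we take the syntomic complexes $\Lambda(r)$, $r \in \Z$, of Bhatt-Lurie
\cite[\S~8]{BL}. These equal $\mu_{p^m}^{\otimes r}$ where $p$ is invertible and
$W_m\Omega^r_{\log}[-r]$ on regular $\F_p$-schemes. On semistable schemes, they
are Sato's Tate twists \cite{BM}.

To an arithmetic scheme $U$, we attach in \S~\ref{sec:Cons} a category $\sD_c(U)$
of \emph{constructible complexes}. It is glued from the usual constructible
complexes on $U[1/p]$ and the complexes generated by coherent ones on Kato's site
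of $U \otimes \F_p$. Each $\sF \in \sD_c(U)$ has discrete cohomology groups
$H^i(U,\sF)$ and profinite cohomology groups with compact support $H^i_c(U,\sF)$.
When $p = 2$, the latter, and the relative groups below, carry the usual
modification at the real place. Our main result is the following.

\begin{thm}\label{thm:Main-1}
Let $U$ be any arithmetic scheme. There are an object $K_U \in \sD_c(U)$ and a
continuous trace map $H^1_c(U,K_U) \to \Lambda$ such that the functor
$\D = \sHom(-,K_U)$ has the following properties.
\begin{enumerate}
\item For all $\sF \in \sD_c(U)$ and $i \in \Z$, the pairing
\[
H^i(U,\D\sF) \times H^{1-i}_c(U,\sF) \to \Lambda
\]
is a perfect pairing of topological abelian groups.
\item $\D$ preserves $\sD_c(U)$, and $\sF \to \D\D\sF$ is an isomorphism for all
$\sF \in \sD_c(U)$.
\item If $f \colon U' \to U$ is proper, then $f_*$ preserves constructibility and
$f_* \D \cong \D f_*$.
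\item $\Lambda(r)$ is constructible for every $r \in \Z$. If $X$ is any
compactification of $U$ and $D$ is any closed subscheme with support
$X \setminus U$, then
\[
H^i_c(U,\Lambda(r)) \cong {\varprojlim}_n H^i(X,nD;\Lambda(r))
\]
as profinite groups, and each term of the limit is finite.
\end{enumerate}
\end{thm}

For schemes over $\F_p$, the complex $K_U$ is Kato's, and parts (1)--(3) follow
quickly from his theory and Deligne's coherent duality with compact support
\cite{Deligne}. Most of our work goes into mixed characteristic, where we know of
no earlier dualizing complex of this kind for singular schemes.

\subsection{Poincar{\'e} duality and regularity}
The complex $\D\Lambda(r)$ plays the role of {\'e}tale Borel-Moore motivic
homology. Our second result compares it with cohomology.

\begin{thm}\label{thm:Main-2}
Let $U$ be an arithmetic scheme of pure dimension $d$.
\begin{enumerate}
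\item If $U$ is regular, then $K_U \cong \Lambda(d)[2d]$, and the product induces
isomorphisms $\Lambda(r)[2d] \xrightarrow{\cong} \D\Lambda(d-r)$ for all $r \in \Z$.
\item If $\Lambda(r)[2d]$ is isomorphic to $\D\Lambda(d-r)$ for $r = d+1$ and for
$r = d+p$, then $U$ is regular at all its points of characteristic $p$.
\end{enumerate}
\end{thm}

Thus the passage to homology in Theorem~\ref{thm:Main-1} cannot be avoided once
$U$ has a singular point of characteristic $p$. We do not obtain a description of
this homology by algebraic cycles. In the regular case, the two theorems give a
statement of the same shape as \eqref{eqn:GK}.

\begin{cor}\label{cor:Main-3}
Let $U$ be a regular arithmetic scheme of pure dimension $d$, and let $X$ and $D$
be as in Theorem~\ref{thm:Main-1}(4). For all $i, r \in \Z$, the product induces a
perfect pairing
\[
H^i(U,\Lambda(r)) \times {\varprojlim}_n H^{2d+1-i}(X,nD;\Lambda(d-r)) \to \Lambda.
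\]
In particular, the two groups in \eqref{eqn:GK} are Pontryagin dual for all $i$,
$r$, $D$, $d$ and $k$.
\end{cor}

\subsection{Duality for $p$-adic nearby cycles}
Kato and Suzuki \cite{KS} defined the $p$-adic nearby cycles $\Psi$ on the
relatively perfect site of the special fiber. They proved a duality for the nearby
cycles of Tate twists on a smooth scheme over a discrete valuation ring. For
arithmetic schemes, we can allow any reduction and any coefficients.

\begin{thm}\label{thm:Main-4}
Let $U$ be an arithmetic scheme and $\sG$ a bounded constructible complex of
$\Lambda$-modules on $U[1/p]$. Then $\Psi\sG$ is constructible and
$\D\Psi\sG \cong \Psi\D\sG[-1]$.
\end{thm}

\subsection{Overview of proofs}
In \S~\ref{sec:Cons}, we define $\sD_c(U)$ and the cohomology with compact support.
The punctured formal neighborhoods of the boundary are relatively perfect over $U$.
Hence every constructible complex can be evaluated on them, and this gives the
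pairing.

In \S~\ref{sec:Syn}, we reduce the syntomic complexes modulo $p$ and modulo the
class $v_1$. This reduction underlies the Bhatt-Lurie duality over $\Z_p$, and the
two filtrations which we use are those of Bhatt-Mathew \cite{BM}. The key point is
that on a regular scheme their common graded ring is a Poincar{\'e} algebra over
the special fiber, even if that fiber is not reduced.

In \S~\ref{sec:Dual}, we deduce from this and from alterations that $\Psi$
preserves constructibility. We can then glue the dualizing complexes of $U[1/p]$
and $U \otimes \F_p$. In \S~\ref{sec:Reg}, we identify the top piece of the
Poincar{\'e} algebra with the dualizing sheaf of the special fiber. A pairing of
two-term complexes, modeled on Milne's \cite{Milne-Duality}, then gives
Theorem~\ref{thm:Main-2}(1). Biduality on singular schemes follows by a second use
of alterations. We prove Theorem~\ref{thm:Main-2}(2) in \S~\ref{sec:Conv}.

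\subsection{Notation}
For a scheme $Y$, we write $Y_s = Y \otimes \F_p$ and $Y_\eta = Y[1/p]$. We let
$\iota$ and $j$ be their inclusions in $Y$, and $F$ the Frobenius of $Y_s$. We put
$\mu = \mu_{p^m}$. A \emph{compactification} of $U$ is a proper $\Z$-scheme $X$
containing $U$ as a schematically dense open subscheme. If $I$ is the ideal of $D$,
then $nD$ is defined by $I^n$.

Derived categories are regarded as stable $\infty$-categories, and functors
between them are derived. In particular, $P/p$ is a cone if $P$ is a complex. We
bound the cardinality of the objects of big sites in the usual way. The cotangent
complex $L_R$ and its exterior powers $L\Omega^a_R$ are taken over $\Z$. We write
$(-)^\vee$ for the Pontryagin dual. A pairing of topological groups is
\emph{perfect} if it identifies each with the Pontryagin dual of the other.

\section{Constructible complexes}\label{sec:Cons}
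In this section, we recall the dualities on $U_s$ and $U_\eta$, and glue the two
categories of coefficients. We then define cohomology with compact support.

\subsection{The dualities of Kato and Artin-Verdier}
We shall call a morphism $V \to Y$ \emph{relatively perfect}, or rp, if it is flat
and the relative Frobenius of $V_s \to Y_s$ is an isomorphism. This implies that
$L_{V/Y}/p = 0$.

Let $Y$ be an arithmetic scheme over $\F_p$. Kato's site $Y_\rp$ is the category
of rp $Y$-schemes with the {\'e}tale topology. By a \emph{coherent complex}, we mean
a complex $P$ of $\sO_Y$-modules with coherent cohomology, not necessarily bounded.
It defines an object of $\sD(Y_\rp,\Lambda)$ by pull-back, and $F_*P$ defines the
same object. We let $\sD_c(Y)$ be the thick subcategory generated by the coherent
complexes.

Let $\omega_m$ be the dualizing complex of $W_mY$ over $\Lambda$, and let
$C \colon F_*\omega_m \to \omega_m$ be the trace of Frobenius. Both extend to
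$Y_\rp$. We put $K_Y = \fib(1 - C \colon \omega_m \to \omega_m)$ and
$P^\dagger = \sHom_{\sO_Y}(P,\omega_1)$. The canonical map
$\epsilon \colon \omega_1[-1] \to \omega_m[-1] \to K_Y$ satisfies
$\epsilon C = \epsilon$.

\begin{thm}[Kato {\cite[\S\S~3--4]{Kato-1}, \cite[\S\S~3--4]{Kato-2}}]\label{thm:Kato}
The complex $K_Y$ lies in $\sD_c(Y)$ and the following hold.
\begin{enumerate}
\item For a bounded coherent complex $P$, the map $\epsilon$ induces an isomorphism
$P^\dagger[-1] \to \sHom_\Lambda(P,K_Y)$ on $Y_\rp$.
\item If $Y$ is smooth of pure dimension $d$, then
$K_Y \cong W_m\Omega^d_{\log}[d]$, and the product identifies $W_m\Omega^r_{\log}$
with $\sHom_\Lambda(W_m\Omega^{d-r}_{\log},W_m\Omega^d_{\log})$ on $Y_\rp$.
\end{enumerate}
\end{thm}

Part (1) extends to unbounded $P$. Indeed, both sides send complexes in degrees
$\le -n$ to complexes in degrees $\ge n - c$, for a constant $c$. This settles the
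case where $P$ is bounded above. Both sides also turn
$P = \varinjlim \tau^{\le n}P$ into a limit.

If $Y$ is proper, the Grothendieck trace of $W_mY$ is invariant under $C$ and
induces $\Tr_s \colon H^1(Y,K_Y) \to \Lambda$. The composite $\Tr_s \circ \epsilon$
is the Grothendieck trace of $Y$, with values in $p^{m-1}\Lambda \cong \F_p$. By
(1) and coherent duality, $\Tr_s$ induces
\begin{equation}\label{eqn:Kato-global}
\Hom(\sF,K_Y) \xrightarrow{\cong} H^1(Y,\sF)^\vee \quad \text{for } \sF \in \sD_c(Y).
\end{equation}

Suppose instead that $Y$ is an arithmetic scheme with structure map
$a \colon Y \to \Spec \Z[1/p]$. We let $\sD_c(Y)$ be the category of bounded
constructible complexes of $\Lambda$-modules on the small {\'e}tale site, and put
$K_Y = a^!\mu[2]$. This complex satisfies biduality \cite[Th.~finitude]{SGA4h}. It
is $\mu^{\otimes d}[2d]$ if $Y$ is regular of pure dimension $d$, by Gabber's
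purity theorem \cite[Expos{\'e}~XVI]{ILO}. Artin-Verdier duality
\cite[II.3, II.7]{Milne-ADT} gives a trace $\Tr_\eta \colon H^1_c(Y,K_Y) \to \Lambda$
which induces isomorphisms of finite groups
\begin{equation}\label{eqn:AV}
\Hom(\sG,K_Y) \xrightarrow{\cong} H^1_c(Y,\sG)^\vee \quad \text{for } \sG \in \sD_c(Y).
\end{equation}

\subsection{The glued category}\label{sec:Glue}
Let $B$ be a ring, $I$ a finitely generated ideal and $\wh{B}$ the $I$-adic
completion. For a bounded below complex $\sG$ of {\'e}tale $\Lambda$-modules on
$\Spec B$, one has
\begin{equation}\label{eqn:Gabber}
R\Gamma(\wh{B},\sG) \cong R\Gamma(B/I,\sG), \qquad
R\Gamma_{V(I)}(B,\sG) \cong R\Gamma_{V(I)}(\wh{B},\sG).
\end{equation}
These are Gabber's affine base change theorem \cite{Gabber} and the formal gluing
theorem \cite[Theorems~5.4, 6.4]{BM-arc}.

Let $U$ be an arithmetic scheme and $\Spec A \subset U$ an affine open. An rp
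algebra $B$ over $A/pA$ has vanishing relative cotangent complex. It therefore
lifts uniquely to a $p$-adically complete flat $A$-algebra $\wt{B}$. Following
\cite{KS}, we define
\[
\Psi \colon \sD(U_{\eta,\et},\Lambda) \to \sD(U_{s,\rp},\Lambda)
\]
by sheafifying $B \mapsto R\Gamma(\wt{B}[1/p],\sG)$. If $\sG$ is bounded below,
then \eqref{eqn:Gabber} with $I = (p)$ shows that no sheafification is needed. It
also shows that for every quasi-compact separated rp $U$-scheme $V$, one has
\begin{equation}\label{eqn:Psi}
\Psi\sG(V_s) = \cone\big(R\Gamma(V_\et,j_!\sG) \to R\Gamma(V_{\eta,\et},\sG)\big).
\end{equation}

We let $\sD(U)$ be the category of triples
$\sF = (\sF_\eta,\sF_s,\sF_s \to \Psi\sF_\eta)$. We call $\sF$ \emph{constructible},
and write $\sF \in \sD_c(U)$, if $\sF_\eta \in \sD_c(U_\eta)$ and
$\sF_s \in \sD_c(U_s)$. We have the usual functors
\[
j_!\sG = (\sG,0), \quad j_*\sG = (\sG,\Psi\sG), \quad \iota_*P = (0,P), \quad
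\iota^!\sF = \fib(\sF_s \to \Psi\sF_\eta).
\]
The thick subcategory $\sD_c(U)$ is generated by the objects $j_!\sG$ with $\sG$
constructible and $\iota_*P$ with $P$ coherent. We refer to these as the
\emph{generators}.

Since $\Psi$ is lax monoidal, $\sD(U)$ has a componentwise tensor product. By
adjunction, its internal Hom satisfies
\begin{equation}\label{eqn:Hom}
\sHom(j_!\sG,\sE) = j_*\sHom(\sG,\sE_\eta), \qquad
\sHom(\iota_*P,\sE) = \iota_*\sHom(P,\iota^!\sE).
\end{equation}
In particular, it commutes with restriction to {\'e}tale $U$-schemes.

For $\sF \in \sD_c(U)$ and $V$ as above, we put
\[
\sF(V) = R\Gamma(V_{\eta,\et},\sF_\eta) \times_{\Psi\sF_\eta(V_s)} \sF_s(V_s)
\]
and $H^i(U,\sF) = H^i(\sF(U)) = \Hom(\Lambda,\sF[i])$. By \eqref{eqn:Psi}, the
complex $j_!\sG(V)$ is the {\'e}tale cohomology of the usual extension by zero.

Let $f \colon U' \to U$ be proper. By \eqref{eqn:Psi} and proper base change,
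$\Psi f_* \cong f_*\Psi$ on bounded below complexes. We can therefore define $f_*$
on $\sD_c(U')$ componentwise. It is lax monoidal and commutes with $j_!$, $j_*$ and
$\iota_*$. It sends generators to generators, by the finiteness theorems and flat
base change. Hence it preserves constructibility.

\subsection{Cohomology with compact support}\label{sec:Hc}
We fix a compactification $g \colon U \to X$ and a closed subscheme $D$ with support
$X \setminus U$. Let $\Spec A \subset X$ be an affine open, $I \subset A$ the ideal
of $D$, and $B$ an rp $A$-algebra. We write $\wh{B}$ for the $I$-adic completion
and $U_B = U \times_X \Spec B$.

\begin{lem}\label{lem:Completion}
For a finite $A$-module $M$, one has
$M \otimes_A \wh{B} = \varprojlim_n (M/I^nM \otimes_A B)$. The $A$-algebra $\wh{B}$
is rp.
\end{lem}
\begin{proof}
The right side is exact in $M$, by the Artin-Rees lemma and the flatness of $B$.
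The two sides agree when $M$ is free. This proves the formula and the flatness of
$\wh{B}$. Taking $M = F_*(A/pA)$, we see that the relative Frobenius of
$\wh{B}/p\wh{B}$ is the completion of that of $B/pB$.
\end{proof}

For $\sF \in \sD_c(U)$, we can now define
\[
g_!\sF(B) = \fib\big(\sF(U_B) \to \sF(U_{\wh{B}})\big).
\]
For a metrizable profinite set $\Sigma$, let $A^\Sigma$ be the ring of locally
constant functions $\Sigma \to A$. We put
\[
R\Gamma_c(U,\sF)(\Sigma) = \fib\Big({\lim}_A\, g_!\sF(A^\Sigma) \to
\big({\lim}_A\, g_!\sF(A^\Sigma \otimes \CC)\big)^{t}\Big).
\]
The limits run over the affine opens of $X$, and $(-)^t$ is Tate cohomology for
complex conjugation. We let $H^i_c(U,\sF)$ be the cohomology of this complex when
$\Sigma$ is a point.

\begin{prop}\label{prop:Hc}
We have the following.
\begin{enumerate}
\item For $\sE \in \sD_c(X)$, one has
$g_!(\sE|_U)(B) = \fib(\sE(B) \to \sE(\wh{B}))$. In particular, there is a natural
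map $H^i_c(U,\sE|_U) \to H^i_c(X,\sE)$.
\item $H^i_c(U,j_!\sG)$ is the classical group $H^i_c(U_\eta,\sG)$. If $P$ is a
coherent sheaf on $U_s$ with coherent extension $\ov{P}$ to $X_s$, then
$H^i_c(U,\iota_*P) = \varprojlim_n H^i(X_s,I^n\ov{P})$.
\item For $\sF \in \sD_c(U)$, the functor
$\Sigma \mapsto H^i(R\Gamma_c(U,\sF)(\Sigma))$ is represented by a metrizable
profinite group. This group is finite if $U = X$.
\end{enumerate}
\end{prop}
\begin{proof}
Part (1) says that $\sE$ has the same cohomology with support in $V(I)$ on $B$ and
on $\wh{B}$. For $j_!\sG$, this is \eqref{eqn:Gabber}. For $\iota_*P$, it holds
because the flat $A$-algebras $B$ and $\wh{B}$ agree modulo each $I^n$.

For (2), extend $\sG$ by zero to $X_\eta$. Then $j_!\sG(\wh{B}) = 0$ by
\eqref{eqn:Gabber}, and the first claim follows from (1). The second follows from
(1) and Lemma~\ref{lem:Completion}, since the groups $H^i(X_s,I^n\ov{P})$ are finite.

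The same computation with $A^\Sigma$ in place of $A$ proves (3) for the objects in
(2). The functors $P \mapsto g_!\iota_*P(B)$ have uniformly bounded amplitude. By
truncation, they satisfy Zariski descent for every coherent complex. Hence
$P \mapsto R\Gamma_c(U,\iota_*P)(\Sigma)$ has bounded amplitude too. It therefore
remains to show that (3) passes to cones and retracts.

Surjections of profinite groups have continuous sections. Hence the representable
functors are stable under kernels and cokernels. Consider an extension of
presheaves of a profinite group $G''$ by a profinite group $G'$. Lifting the
identity of $G''$ identifies its underlying presheaf of sets with $G' \times G''$.
So the extension is representable, and (3) follows.
\end{proof}

Part (3) makes $H^i_c(U,\sF)$ a profinite group. By the Yoneda lemma, the map in (1)
and all maps induced by morphisms of $\sD_c(U)$ are continuous.

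\section{Syntomic complexes modulo $v_1$}\label{sec:Syn}
In this section, we shall prove Theorem~\ref{thm:Main-1}(4) and determine the
structure of the syntomic complexes on regular schemes.

For a ring $R$, let $\Lambda(r)_s(R)$ be the syntomic cohomology modulo $p^m$ of
its $p$-adic completion. It vanishes for $r < 0$ and commutes with sifted colimits
\cite[\S~7.4]{BL}. The multiplicative {\'e}tale comparison map \cite[\S~8.3]{BL}
makes
\[
\Lambda(r) = \big(\mu^{\otimes r},\ B \mapsto \Lambda(r)_s(\wt{B})\big)
\]
a graded commutative algebra in $\sD(U)$. Its sections are, by definition, the
syntomic cohomology of schemes of \cite[\S~8.4]{BL}. We write $\F_p(r)$ for the
same construction modulo $p$.

There is a class $v_1 \in H^0(\Z,\F_p(p-1))$ which is invertible over $\Z[1/p]$.
For every ring $R$, one has by \cite[Theorem~5.1]{BM} that
\begin{equation}\label{eqn:v1}
\F_p(*)(R)[v_1^{-1}] \cong R\Gamma(R[1/p],\mu_p^{\otimes *}).
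\end{equation}

\subsection{The two filtrations}
Let $\sQ$ be the category of $p$-torsion free quasiregular semiperfectoid rings.
For $R \in \sQ$, let $\Delta\{r\}$ be the twisted prismatic cohomology of $R$
modulo $p$. Let $\sN^{\ge a}\{r\} \subset \Delta\{r\}$ be the Nygaard filtration.
Its graded pieces $N^a$ do not depend on $r$, they vanish for $a < 0$, and
$N^0 = R/p$. Let $T^r$ be the twisted Hodge-Tate cohomology modulo $p$. We recall
the following facts from \cite[\S~2]{BM} and \cite[Theorem~12.2]{BS}.
\begin{enumerate}
\item[(a)] $\F_p(r)_s(R)$ is the fiber of
$\varphi_r - 1 \colon \sN^{\ge r}\{r\} \to \Delta\{r\}$.
\item[(b)] The maps $\varphi_r$ induce an injection of graded rings $N^* \to T^*$.
There is a natural class $\theta \in N^p$ such that $T^* = N^*[\theta^{-1}]$.
\item[(c)] $v_1$ lies in $\sN^{\ge p}\{p-1\}$ and has class $\theta$ in $N^p$.
Multiplication by $v_1$ on $\Delta\{*\}$ is injective with cokernel $T^*$.
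\end{enumerate}

We shall work with complexes of functors on $\sQ$, where all identities hold
strictly. Right Kan extension is exact and lax monoidal, and carries them to
$p$-torsion free quasisyntomic rings. The functors below extend further to all
rings, by left Kan extension from polynomial rings (see \cite[\S~2.1]{BM}). We keep
the same notation for these extensions.

Put $M^* = N^*/\theta$. Let $\Fil^aT^r$ be the image of $\sN^{\ge a}\{r\}$. For
$a \equiv r \bmod p$, let $\Fil_aT^r = \theta^{(r-a)/p}N^a$. Since $\theta$ is a
non-zero divisor, we have
\begin{equation}\label{eqn:strict}
v_1x \in \sN^{\ge a+p} \iff x \in \sN^{\ge a}.
\end{equation}
Hence both filtrations are multiplicative, with graded pieces
\[
\Fil^a/\Fil^{a+1} = M^a = \Fil_a/\Fil_{a-p}.
\]
For the $R/p$-module structure on $T^r$ given by (b), the second identification is
linear. The first identifies $\Fil^a/\Fil^{a+1}$ with $F_*M^a$
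(see \cite[\S~3.1]{BM}).

We define a two-term complex in degrees $0$ and $1$ by
\[
S^r = \big[\Fil^rT^r \times_{M^r} \Fil_rT^r \to T^r\big], \qquad (x,y) \mapsto y - x.
\]
We give $S^*$ the product
\begin{equation}\label{eqn:product}
(x,y)(x',y') = (xx',yy'), \qquad (x,y)\, t' = xt', \qquad t\,(x',y') = ty',
\end{equation}
where $t$ and $t'$ have degree one.

\begin{lem}\label{lem:S}
The reduction of the graded algebra $\F_p(*)_s$ modulo $v_1$ is $S^*$. Hence there
are triangles in $\sD(U)$, linear over $\F_p(*)$,
\begin{equation}\label{eqn:Bockstein}
\F_p(r) \xrightarrow{v_1} \F_p(r+p-1) \to \iota_*S^{r+p-1}
\xrightarrow{\delta} \F_p(r)[1].
\end{equation}
\end{lem}
\begin{proof}
The map $\sN^{\ge r}\{r\} \to \Fil^rT^r \times_{M^r} N^r$ is surjective. By
\eqref{eqn:strict}, its kernel is $v_1\sN^{\ge r-p+1}\{r-p+1\}$. The two
projections to $T^r$ are induced by the inclusion and by $\varphi_r$. Finally,
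\eqref{eqn:product} is the usual product on the homotopy equalizer of two ring
homomorphisms.
\end{proof}

Let $S^r_1$ and $S^r_2$ be the subcomplexes of $S^r$ defined in degree zero by
$x = 0$ and $y = 0$, respectively. We have
\begin{equation}\label{eqn:S12}
\begin{aligned}
S^r_1 &\simeq (T^r/\Fil_{r-p})[-1], & \quad S^r/S^r_1 &= \Fil^rT^r,\\
S^r_2 &\simeq (T^r/\Fil^{r+1})[-1], & \quad S^r/S^r_2 &= \Fil_rT^r.
\end{aligned}
\end{equation}
Put $G^a(R) = (L\Omega^a_R/p)[-a]$. On $\sQ$, this is concentrated in degree zero.

\begin{lem}\label{lem:MG}
There is a natural exact sequence of graded $N^*$-modules on $\sQ$,
\[
0 \to M^* \to G^* \xrightarrow{\partial} G^{*-p} \to 0,
\]
in which the first map is a ring homomorphism.
\end{lem}
\begin{proof}
For $R \in \sQ$, the spectra $\THH(R)/p$ and $\HH(R)/p$ have even homotopy. Their
homotopy rings are $N^*$ and $G^*$, by \cite[\S\S~5, 7]{BMS} and \cite[\S~13]{BS}.
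By B{\"o}kstedt's calculation, $\pi_*(\THH(\Z)/p)$ is free over $\F_p[\theta]$ on
classes of degrees $0$ and $2p-1$ (compare \cite[\S~2.1]{BM}). This gives a
triangle of $\THH(\Z)/p$-modules
\[
\F_p[2p-1] \to \THH(\Z)/(p,\theta) \to \F_p.
\]
We extend scalars to $\THH(R)/p$, use that $\THH(R) \otimes_{\THH(\Z)} \Z = \HH(R)$,
and take homotopy groups.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main-1}(4)]
By Lemma~\ref{lem:S} and the vanishing in negative weights, $\Lambda(r)_s$ is a
finite iterated extension of functors $S^a$. By the second line of \eqref{eqn:S12}
and Lemma~\ref{lem:MG}, it is a finite iterated extension of shifts of functors
$G^a$. This holds naturally on all rings.

For $A \to B$ as in \S~\ref{sec:Hc}, we have $G^a(B) = G^a(A) \otimes_A B$. The
complex $G^a(A)$ is an extension of shifts of $L\Omega^a_A \otimes_A A/pA$ and
$L\Omega^a_A \otimes_A A[p]$, which are coherent. So $\Lambda(r)$ is constructible.

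The group $H^i(X,nD;\Lambda(r))$ is $H^i_c(X,-)$ of the fiber of
$\Lambda(r)_X \to \Lambda(r)_{nD}$, and is therefore finite. By
Proposition~\ref{prop:Hc}(1), it remains to show that
\[
\Lambda(r)(\wh{B}) \cong {\lim}_n\, \Lambda(r)(B/I^nB).
\]
For the part $j_!\mu^{\otimes r}$, this follows from \eqref{eqn:Gabber}. For the
part $\Lambda(r)_s$, it suffices to treat $G^a$. The map
$\{G^a(A) \otimes_A A/I^n\}_n \to \{G^a(A/I^n)\}_n$ is a pro-isomorphism in each
degree, because $A$ is Noetherian \cite[\S~4]{Morrow-pro}. We tensor with $B$ and
pass to the limit. By Lemma~\ref{lem:Completion}, we get
$\lim_n G^a(B/I^nB) = G^a(A) \otimes_A \wh{B} = G^a(\wh{B})$.
\end{proof}

\subsection{The Poincar{\'e} algebra}\label{sec:PA}
Let $(R,\fm)$ be the strict Henselization of an arithmetic scheme at a closed point
of characteristic $p$, and let $k = R/\fm$. We write
$\ov{M}^* = M^*(R) \otimes_{R/p} k$, and define $\ov{G}^*$ in the same way. We call
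the upper index the \emph{weight}. Consider the triangle
\begin{equation}\label{eqn:cot}
L_R \otimes_R k \to L_k \to L_{k/R}.
\end{equation}
Here $L_k = k[1]$, and the second map sends its generator to
$p \in \fm/\fm^2 = H^{-1}(L_{k/R})$.

We put $\fn = \fm/(\fm^2 + pR)$ and write $L_R \otimes k = \fn \oplus L'$, with $L'$
in degrees $\le -1$. Then
\begin{equation}\label{eqn:Gbar}
H^*(\ov{G}^*) = {\bigwedge} \fn \otimes \Gamma, \qquad
\Gamma = {\bigoplus}_a H^*\big(({\textstyle\bigwedge^a} L')[-a]\big).
\end{equation}
The space $\fn$ has weight and degree one, and $\Gamma$ lies in degrees $\le 0$.
Since $N^1 = M^1 = G^1$, the map $\partial$ is linear over $\bigwedge\fn$. We let
$\lambda \in H^1(M^p(\Z))$ be the boundary of $1 \in G^0(\Z)$.

\begin{lem}\label{lem:PA}
Assume that $R$ is regular of dimension $d$, and put $w = d+p-1$. Then
$H^*(\ov{M}^*)$ has finite dimension and lies in weights $0, \ldots, w$. Moreover,
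$\ov{M}^w \cong k[-d]$, and the products
$\ov{M}^a \otimes \ov{M}^{w-a} \to \ov{M}^w$ are perfect pairings.
\end{lem}
\begin{proof}
We have $L_{k/R} = \fm/\fm^2[1]$. Suppose first that $p \in \fm^2$. By
\eqref{eqn:cot}, we have $\dim \fn = d$ and $L' \cong L_k$. So
$\Gamma = H^0(\ov{G}^*)$ is a divided power algebra on a class $y$ of weight one.
It maps isomorphically to the corresponding algebra for the ring $k$. The same is
true with the perfectoid ring $\sO_{\CC_p}$ in place of $R$.

For that ring, $N^*$ is polynomial on a class of weight one and $\theta$ generates
$N^p$. Hence its $M^a$ vanishes for $a \ge p$. By naturality, $\partial$ maps the
weight $a$ part of $\Gamma$ bijectively to the weight $a-p$ part, for each
$a \ge p$. It follows that $\partial$ is surjective on \eqref{eqn:Gbar}, and that
\[
H^*(\ov{M}^*) = {\bigwedge}\fn \otimes k[y]/(y^p)
\]
as algebras. The lemma follows in this case.

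Suppose next that $p \notin \fm^2$. Then $\dim \fn = d-1$ and $L' = 0$, so
$\partial = 0$ on \eqref{eqn:Gbar}. Thus $H^*(\ov{M}^*)$ has a basis consisting of
the square-free monomials $x_J$ in a basis of $\fn$, and of the products
$x_J\lambda$. The only one of weight $w$ is $x_1 \cdots x_{d-1}\lambda$, which has
degree $d$. The difference between weight and degree is $0$ for $x_J$ and $p-1$ for
$x_J\lambda$. Hence only products of the form $x_J \cdot x_{J'}\lambda$ contribute
to the pairing. On these, it is the exterior product, which is perfect.
\end{proof}

\begin{prop}\label{prop:Reg}
Let $U$ be a regular arithmetic scheme of pure dimension $d$, flat over $\Z$. Put
$w = d+p-1$. The following hold in $\sD(U_{s,\rp},\Lambda)$, where functors on
rings are evaluated on the lifts $\wt{B}$.
\begin{enumerate}
\item Each $M^a$ is a perfect complex on $U_s$, and $M^a = 0$ for $a > w$. One has
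$M^w = \sL[-d]$ for a line bundle $\sL$, and
$M^a \cong \sHom_{\sO}(M^{w-a},M^w)$.
\item $\Fil^aT^r = 0$ for $a > w$, and $\Fil_aT^r \cong T^r$ for $a > w-p$.
\item $\F_p(r)_s \cong \Psi\mu_p^{\otimes r}$ for $r > d$. That is,
$\F_p(r) \cong j_*\mu_p^{\otimes r}$ for $r > d$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma~\ref{lem:MG}, $M^a$ comes from a bounded above coherent complex on $U_s$.
So (1) follows from Lemma~\ref{lem:PA} and Nakayama's lemma. The second half of (2)
follows from (1), because $T^* = N^*[\theta^{-1}]$.

Let $\Spec A \subset U$ be an affine open. The Nygaard filtration of a regular ring
is complete \cite[Theorem~4.15]{BM}. Hence (1) gives $\Fil^aT^r(A) = 0$ for $a > w$.
Now $T^r$ is a colimit of extensions of the $M^b$, and $T^r/\Fil^a$ is a finite
extension of the $F_*M^b$. Both therefore commute with rp base change, and so does
$\Fil^aT^r$. This proves (2).

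By (2) and the first line of \eqref{eqn:S12}, we have $S^r = 0$ for $r > w$. So
$v_1 \colon \F_p(r) \to \F_p(r+p-1)$ is an isomorphism for $r > d$. Part (3) now
follows from \eqref{eqn:v1}.
\end{proof}

\section{The dualizing complex}\label{sec:Dual}
We keep the notation $U$, $X$ and $D$ of \S~\ref{sec:Hc}. Our goal in this section
is to construct $K_U$ and to prove parts (1) and (3) of Theorem~\ref{thm:Main-1}.

\subsection{Constructibility of nearby cycles}
Choose an imaginary quadratic field in which $p$ splits. By inverting one element
of its ring of integers, we get an {\'e}tale $\Z$-algebra $O$ with $O/pO = \F_p$.
Put $Y = X \otimes O$. Then $Y_s = X_s$, and $\Psi$ factors through restriction
from $X_\eta$ to $Y_\eta$. The scheme $Y$ has no real points.

\begin{lem}\label{lem:Gen}
Let $\sG \in \sD_c(X_\eta)$. Then $\sG|_{Y_\eta}$ lies in the thick subcategory
generated by the complexes $(f_*\F_p)|_{Y_\eta}$, where $f \colon X' \to X$ is
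proper and $X'$ is regular.
\end{lem}
\begin{proof}
We can assume that $\sG$ is a sheaf of $\F_p$-vector spaces, and work with
$\F_p$-coefficients. Let $\sE \in \sD_c(Y_\eta)$. By biduality and \eqref{eqn:AV},
the group $\Hom(\sE,\sG[1])$ is dual to $H^0_c(Y_\eta,\sE \otimes \D\sG)$. As $Y$
has no real points, there is an integer $n$, depending only on $\sG$, such that this
vanishes when $\sE$ lies in degrees $\ge n$. Hence any map $\sG \to \sG'$ of
constructible complexes whose cone lies in degrees $\ge n$ is split injective on
$Y_\eta$.

By \cite[IX.2.14]{SGA4}, $\sG$ has a right resolution by sheaves $\pi_*\F_p$, with
$\pi$ finite. By Zariski's main theorem, each $\pi$ extends to a finite map
$Z \to X$. Taking for $\sG'$ a long initial segment of the resolution, we reduce to
$\sG = \pi_*\F_p$.

By de Jong's theorems \cite[Theorems~4.1, 8.2]{dJ}, $Z$ has a proper hypercover by
regular schemes. Let $f_\bullet$ be their maps to $X$. By cohomological descent,
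$\sG$ is the totalization of $f_{\bullet *}\F_p$. We take for $\sG'$ the $n$-th
partial totalization.
\end{proof}

\begin{prop}\label{prop:Psi}
The functor $\Psi$ maps $\sD_c(U_\eta)$ to $\sD_c(U_s)$.
\end{prop}
\begin{proof}
Extending by zero, we can assume $U = X$. Recall that $f_*$ commutes with $\Psi$
and preserves constructibility. By Lemma~\ref{lem:Gen}, it therefore suffices to
treat $\Psi\F_p$ on a connected regular scheme. If this scheme has positive
characteristic, then $\Psi = 0$. Otherwise, Proposition~\ref{prop:Reg}(3) gives
$\Psi\F_p \cong \F_p(r)_s$ for a large multiple $r$ of $p-1$. This is constructible
by Theorem~\ref{thm:Main-1}(4).
\end{proof}

\subsection{Construction of the pairing}
Write $K_\eta$ and $K_s$ for the dualizing complexes of $X_\eta$ and $X_s$. Let
$b \colon \iota_*\Psi K_\eta[-1] \to j_!K_\eta$ be the boundary map of the triangle
$j_! \to j_* \to \iota_*\Psi$. By Proposition~\ref{prop:Psi} and
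\eqref{eqn:Kato-global}, there is a unique morphism
\[
\rho \colon \Psi K_\eta[-1] \to K_s
\]
such that $\Tr_s \circ \rho = \Tr_\eta \circ\, b$ on $H^0(X_s,\Psi K_\eta)$. We define
\[
K_X = \cone\big(\iota_*\Psi K_\eta[-1] \xrightarrow{(b,-\rho)}
j_!K_\eta \oplus \iota_*K_s\big), \qquad K_U = K_X|_U.
\]
These complexes are constructible. Since $\iota^!b$ is an isomorphism, we have
$\iota^!K_X = K_s$. Clearly $(K_X)_\eta = K_\eta$. By \eqref{eqn:Hom} and
Theorem~\ref{thm:Kato}(1), the duals of the generators are
\begin{equation}\label{eqn:Dgen}
\D j_!\sG = j_*\D\sG, \qquad \D\iota_*P = \iota_*P^\dagger[-1].
\end{equation}
In particular, $\D$ preserves $\sD_c(U)$, by Proposition~\ref{prop:Psi}.

By the choice of $\rho$, the sum of $\Tr_\eta$ and $\Tr_s$ vanishes on the image of
$H^0(X_s,\Psi K_\eta)$. As $\Lambda$ is self-injective, there is a map
$\Tr_X \colon H^1_c(X,K_X) \to \Lambda$ which induces both traces. We let $\Tr_U$ be
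its composite with $H^1_c(U,K_U) \to H^1_c(X,K_X)$.

\subsection{Perfectness of the pairing}
\begin{proof}[Proof of Theorem~\ref{thm:Main-1}(1)]
A morphism $\sF \to K_U[i]$ induces, through $\Tr_U$, a continuous character of
$H^{1-i}_c(U,\sF)$. This gives a transformation of cohomological functors
\[
\Hom(\sF,K_U[i]) \to H^{1-i}_c(U,\sF)^\vee.
\]
It suffices to show that it is bijective on the generators. For $j_!\sG$, this is
\eqref{eqn:AV}, in view of Proposition~\ref{prop:Hc}(2).

For $\iota_*P$, both sides have bounded amplitude in $P$. We can thus assume that
$P$ is a sheaf. By \eqref{eqn:Dgen} and Deligne's formula \cite{Deligne}, the left
side is
\[
\Hom_{\sO_{U_s}}(P,\omega_1[i-1]) =
{\varinjlim}_n \Hom_{\sO_{X_s}}(I^n\ov{P},\omega_1[i-1]).
\]
By Proposition~\ref{prop:Hc}(2), the right side is
$\varinjlim_n H^{1-i}(X_s,I^n\ov{P})^\vee$. The map of
Proposition~\ref{prop:Hc}(1) is natural. Hence our transformation is the colimit of
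the coherent duality isomorphisms on $X_s$.
\end{proof}

In particular, the pair $(K_U,\Tr_U)$ represents the functor
$\sF \mapsto H^1_c(U,\sF)^\vee$. So it does not depend on the choice of $\Tr_X$.

\begin{proof}[Proof of Theorem~\ref{thm:Main-1}(3)]
Extend $f$ to a map of compactifications $f \colon X' \to X$. Then $U' = f^{-1}(U)$.
By part (1), $\Tr_{X'}$ corresponds to a morphism $t \colon f_*K_{X'} \to K_X$. It
induces a transformation $f_*\D \to \D f_*$.

Consider the composites of $t$ with the natural maps from $j_!f_*K_{X'_\eta}$ and
from $\iota_*f_*\omega_1[-1]$. These are given by the classical trace morphisms of
$f_\eta$ and $f_s$. Indeed, the latter induce the same characters on $H^1_c$, and
part (1) applies. By \eqref{eqn:Dgen}, our transformation is therefore the Verdier
duality isomorphism on $j_!\sG$ and the Grothendieck duality isomorphism on
$\iota_*P$.
\end{proof}

Any two compactifications of $U$ are dominated by a third. Applying the last proof
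with $U' = U$ and $\sF = \Lambda$, we see that $K_U$ is independent of $X$. By
part (1), so are the groups $H^i_c(U,\sF)$.

\section{Poincar{\'e} duality and biduality}\label{sec:Reg}
We shall now prove Theorem~\ref{thm:Main-2}(1) and deduce biduality on arbitrary
arithmetic schemes. For the former, we can assume that $U$ is connected and regular
of dimension $d$.

If $p$ is invertible on $U$, the assertion is absolute purity. If $p = 0$ on $U$,
then the rp $U$-schemes are Cartier smooth. Hence
$\Lambda(r) = W_m\Omega^r_{\log}[-r]$ on $U_\rp$ (see \cite[\S~5.1]{LM}), and the
assertion is Theorem~\ref{thm:Kato}(2).

Until \S~\ref{sec:Bidual}, we therefore assume that $U$, and hence $X$, is flat over
$\Z$. We put $w = d+p-1$ and omit $\iota_*$ from the notation.

\subsection{The fundamental class}
\begin{lem}\label{lem:Fund}
The isomorphism $\mu^{\otimes d}[2d] \cong K_{U_\eta}$ extends to a morphism
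$\gamma \colon \Lambda(d)[2d] \to K_U$.
\end{lem}
\begin{proof}
By Theorem~\ref{thm:Main-1}(1) for $X$, it suffices to show that the maps
\[
H^{2d+1}_c(U_\eta,\mu^{\otimes d}) \to H^{2d+1}_c(X_\eta,\mu^{\otimes d}) \to
H^{2d+1}_c(X,\Lambda(d))
\]
are bijective. The first is bijective since $\dim D \le d-1$. For the second, it
suffices to show that $H^i(X_s,\F_p(d)_s) = 0$ for $i \ge 2d$.

We use the rigidity theorem \cite[Theorem~5.2]{AMMN}. It says that for a Henselian
pair $(R,J)$ of $p$-complete rings, the fiber of
$\F_p(d)_s(R) \to \F_p(d)_s(R/J)$ lies in degrees $\le d$. We apply it to the
$p$-completion of $\sO^h_{X,x}$ and its maximal ideal, where $x \in X_s$. The field
$k(x)$ has $p$-rank less than $d$, so $\F_p(d)_s(k(x)) = 0$. Hence the Nisnevich
stalks of $\F_p(d)_s$ lie in degrees $\le d$. The vanishing follows, because $X_s$
has Nisnevich cohomological dimension at most $d-1$.
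\end{proof}

We let $\gamma_1$ be the composite of $\gamma$ with
$p^{m-1} \colon \F_p(d)[2d] \to \Lambda(d)[2d]$.

\subsection{The top piece and the Cartier map}
By \eqref{eqn:S12}, the complex $M^w[-1]$ maps to both $S^w_1$ and $S^w_2$. On the
other hand, Proposition~\ref{prop:Reg}(2) gives morphisms
\[
M^w \xleftarrow{\cong} \Fil^wT^w \to T^w \xleftarrow{\cong} \Fil_wT^w \to M^w
\]
on $U_{s,\rp}$. The first arrow is Frobenius semilinear and the others are linear.
So their composite is given by a linear map $C_\sL \colon F_*\sL \to \sL$.

\begin{lem}\label{lem:alpha}
The two morphisms $M^w[-1] \to S^w$, through $S^w_1$ and through $S^w_2$, coincide.
Their common value $\alpha$ satisfies $\alpha C_\sL = \alpha$, and there is a
triangle
\begin{equation}\label{eqn:alpha}
M^w[-1] \xrightarrow{\alpha} S^w \to M^w.
\end{equation}
\end{lem}
\begin{proof}
On $\sQ$, consider the complex
\[
S' = \big[\Fil^wT^w \times_{M^w} \Fil_wT^w \to \Fil^wT^w \oplus \Fil_wT^w\big],
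\qquad (x,y) \mapsto (-x,y).
\]
Addition in $M^w$ defines a quasi-isomorphism $S' \to M^w[-1]$. Addition in $T^w$
defines a map $S' \to S^w$. Let $\alpha$ be the resulting morphism.

The two morphisms of the lemma are represented by the subcomplexes
$[\Fil_{w-p} \to \Fil_w]$ and $[\Fil^{w+1} \to \Fil^w]$ of $S'$. So both equal
$\alpha$. Next, restrict the inclusion $T^w[-1] \to S^w$ to $\Fil^w[-1]$ or to
$\Fil_w[-1]$. In either case it factors through $S'$, and equals the projection to
$M^w[-1]$ followed by $\alpha$. This gives $\alpha C_\sL = \alpha$. The triangle
follows from the first line of \eqref{eqn:S12} and Proposition~\ref{prop:Reg}(2).
\end{proof}

The scheme $U_s$ is Gorenstein, so $\omega_1 = \omega[d-1]$ for a line bundle
$\omega$. The composite $\gamma_1\delta\alpha$ is a morphism $\sL[d-2] \to K_U$. By
\eqref{eqn:Dgen}, there is a unique linear map $\sigma \colon \sL \to \omega$ such
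that
\begin{equation}\label{eqn:sigma}
\gamma_1\delta\alpha = \epsilon\sigma.
\end{equation}

\begin{lem}\label{lem:sigma}
The map $\sigma$ is an isomorphism.
\end{lem}
\begin{proof}
The identities $\alpha C_\sL = \alpha$ and $\epsilon C = \epsilon$ give
$\epsilon\sigma C_\sL = \epsilon C\sigma$. Both $\sigma C_\sL$ and $C\sigma$ are
linear maps $F_*\sL \to \omega$. Hence they are equal, by \eqref{eqn:Dgen}.

Locally, we can identify $\sL$ with $\omega$, so that $\sigma$ becomes a function.
The $F_*\sO$-module $\sHom(F_*\omega,\omega)$ is freely generated by $C$. So
$C_\sL = C(c \cdot -)$ for a function $c$, and the equality becomes
$c\sigma^p = \sigma$. It follows that in each local ring of $U_s$, the element
$\sigma$ is either a unit or zero.

Suppose that $\sigma$ vanishes on $V_s$, for an open $V \subset U$ with
$V_s \neq \emptyset$. We work on $V$, and can assume that some prime other than $p$
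is invertible there. By \eqref{eqn:alpha}, the morphism $\gamma_1\delta$ factors
through an element of
\[
\Hom(\sL[d-1],K_V) = \Hom_{\sO}(\sL,\omega[-1]) = 0.
\]
By \eqref{eqn:Bockstein} and Proposition~\ref{prop:Reg}(3), $\gamma_1$ then factors
through $j_*\mu_p^{\otimes d}[2d]$.

Let $\sG$ be a constructible complex of $\F_p$-vector spaces on $V_\eta$. Every
morphism $j_!\sG \to K_V$ comes from a morphism $\sG \to \mu_p^{\otimes d}[2d]$. It
therefore extends to $j_*\sG$. By Theorem~\ref{thm:Main-1}(1), the map
\begin{equation}\label{eqn:inj}
H^1_c(V,j_!\sG) \to H^1_c(V,j_*\sG)
\end{equation}
is injective.

Now choose an integral closed subscheme $Z \subset V$ of dimension one which is flat
over $\Z$ and meets $V_s$. Let $\sG$ be the constant sheaf $\F_p$ on $Z_\eta$. Then
\eqref{eqn:inj} factors through the last map of the exact sequence
\[
H^0_c(Z,\F_p) \to H^0(Z_s,\F_p) \to H^1_c(Z_\eta,\F_p) \to H^1_c(Z,\F_p).
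\]
These are the classical groups, by \eqref{eqn:Gabber}. The first map factors through
the group of sections of $\F_p$ on $Z$ with proper support. That group is zero,
since $Z$ is connected and not proper. As $Z_s \neq \emptyset$, the last map is not
injective. This is a contradiction.
\end{proof}

\subsection{The pairing of complexes}
Let us call a pairing $\sF \otimes \sF' \to K_U[n]$ \emph{perfect} if it induces an
isomorphism $\sF \to (\D\sF')[n]$.

\begin{prop}\label{prop:S-dual}
If $r + r' = w$, then the pairing
$S^r \otimes S^{r'} \to S^w \xrightarrow{\gamma_1\delta} K_U[1-2d]$ is perfect.
\end{prop}
\begin{proof}
Formula \eqref{eqn:product} shows that $S^r_1 \cdot S^{r'}_2 = 0$. It therefore
suffices to treat the induced pairings
\[
S^r_1 \otimes (S^{r'}/S^{r'}_2) \to S^w_1 \quad \text{and} \quad
(S^r/S^r_1) \otimes S^{r'}_2 \to S^w_2.
\]
By \eqref{eqn:S12}, these are shifts of the multiplication maps
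\begin{align*}
(T^r/\Fil_{r-p}) \otimes \Fil_{r'}T^{r'} &\to T^w/\Fil_{w-p},\\
\Fil^rT^r \otimes (T^{r'}/\Fil^{r'+1}) &\to T^w/\Fil^{w+1}.
\end{align*}
In the first, $\Fil_a$ is orthogonal to $\Fil_{w-p-a}$. In the second, $\Fil^a$ is
orthogonal to $\Fil^{w+1-a}$. These relations hold strictly on $\sQ$. The
filtrations become finite on $U_{s,\rp}$, by Proposition~\ref{prop:Reg}(2).

We are thus reduced to the graded pieces. By Lemma~\ref{lem:alpha} and
\eqref{eqn:sigma}, the pairing on these is in both cases
\[
M^a \otimes M^{w-a} \to M^w = \sL[-d] \xrightarrow{\epsilon\sigma} K_U[2-2d].
\]
It is perfect by Proposition~\ref{prop:Reg}(1), Lemma~\ref{lem:sigma} and
\eqref{eqn:Dgen}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main-2}(1)]
Let $r + r' = d$. We first show, by induction on $r'$, that
\begin{equation}\label{eqn:mod-p}
\F_p(r) \otimes \F_p(r') \to \F_p(d) \xrightarrow{\gamma_1} K_U[-2d]
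\end{equation}
is perfect. Write $\D' = \D[-2d]$.

If $r' < 0$, then $\F_p(r') = j_!\mu_p^{\otimes r'}$. Both $\F_p(r)$ and
$\D'\F_p(r')$ then lie in the image of $j_*$, by Proposition~\ref{prop:Reg}(3) and
\eqref{eqn:Dgen}. The map between them is an isomorphism on $U_\eta$, and hence on
$U$.

For the induction step, consider the triangles
\begin{gather*}
\F_p(r) \to \F_p(r+p-1) \to S^{r+p-1} \to \F_p(r)[1],\\
\D'\F_p(r') \to \D'\F_p(r'-p+1) \to (\D'S^{r'})[1] \to (\D'\F_p(r'))[1].
\end{gather*}
The pairings \eqref{eqn:mod-p} and that of Proposition~\ref{prop:S-dual} map the
terms of the first to those of the second. The three squares commute up to sign,
because $v_1$ and $\delta$ are linear over $\F_p(*)$. The second map is an
isomorphism by induction, and the third by Proposition~\ref{prop:S-dual}. So the
first is an isomorphism.

Now filter $\Lambda(r)$ and $\Lambda(r')$ by means of the ideals
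$p^a\Lambda \subset \Lambda$. The pairing defined by $\gamma$ induces
\eqref{eqn:mod-p} on complementary graded pieces. It is therefore perfect. The case
$r' = 0$ shows that $\gamma$ is an isomorphism.
\end{proof}

\subsection{Biduality on singular schemes}\label{sec:Bidual}
We again let $U$ be an arbitrary arithmetic scheme.

\begin{proof}[Proof of Theorem~\ref{thm:Main-1}(2)]
We have seen that $\D$ preserves $\sD_c(U)$. It remains to show that the generators
are reflexive. For $\iota_*P$, this follows from \eqref{eqn:Dgen} and coherent
biduality.

For $j_!\sG$, we can assume $U = X$. The biduality map is an isomorphism on
$X_\eta$. So it suffices to check it on the {\'e}tale neighborhood $Y$ of $X_s$. By
Lemma~\ref{lem:Gen}, we can then assume that $j_!\sG = f_*j_!\F_p$, where
$f \colon X' \to X$ is proper and $X'$ is connected and regular. By
Theorem~\ref{thm:Main-1}(3), it suffices to show that $j_!\F_p$ is reflexive on $X'$.

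This is clear if $X'$ has positive characteristic. Otherwise, we use that
$j_!\F_p \cong \F_p(1-p)$. The pairing \eqref{eqn:mod-p} is symmetric and is perfect
for all $r$. Hence every $\F_p(r)$ is reflexive on $X'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main-4}]
Constructibility is Proposition~\ref{prop:Psi}. By \eqref{eqn:Dgen} and biduality,
$\D j_*\sG \cong j_!\D\sG$. The dual of the triangle
$j_!\sG \to j_*\sG \to \iota_*\Psi\sG$ is therefore
\[
\iota_*\D\Psi\sG \to j_!\D\sG \to j_*\D\sG.
\]
The second map is the identity on $U_\eta$, so it is the canonical one. Its fiber is
$\iota_*\Psi\D\sG[-1]$.
\end{proof}

\subsection{The comparison with logarithmic Hodge-Witt sheaves}
\begin{proof}[Proof of Corollary~\ref{cor:Main-3}]
The first assertion follows from Theorem~\ref{thm:Main-1}(1), (4) and
Theorem~\ref{thm:Main-2}(1). Now let $X$ and $D$ be as in \eqref{eqn:GK}. Then
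$\Lambda(r) = W_m\Omega^r_{\log}[-r]$ on $X_\rp$. By Proposition~\ref{prop:Hc}(1),
restriction from $\wh{B}$ to the rings $B/I^nB$ gives continuous maps
\[
H^{i+r}_c(U,\Lambda(r)) \to {\varprojlim}_n H^i_\et(X,W_m\Omega^r_{(X,nD),\log}).
\]
We must show that they are bijective. They are then homeomorphisms, by compactness.

For every $\F_p$-algebra $R$, the cohomology of $W_m\Omega^r_{\log}$ is computed by
the complex
\[
W_m\Omega^r_R \xrightarrow{1-\ov{F}} W_m\Omega^r_R/dV^{m-1}\Omega^{r-1}_R
\]
(see \cite[Corollary~4.2]{Morrow-ENS}). This shows that the groups in the limit are
finite. It also reduces us to showing that each of the two terms for $R = \wh{A}$ is
the limit of those for $R = A/I^n$.

We can assume $I = (h)$. Both terms are finite modules over $W_m(\wh{A})$, the
second through a power of Frobenius. Hence they are $[h]$-adically complete. The
restriction maps to $A/I^n$ are surjective, and their kernels define the $[h]$-adic
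topology by \cite[Lemma~5.2]{GK}. The claim follows.
\end{proof}

\section{Failure of Poincar{\'e} duality at singular points}\label{sec:Conv}
In this last section, we prove Theorem~\ref{thm:Main-2}(2). We shall detect symbols
by their logarithmic differentials, as Geisser and Hesselholt \cite{GH} did in their
work on Vorst's conjecture. In mixed characteristic, we also need the class
$\lambda$. We use the notation of \S~\ref{sec:PA}.

\begin{prop}\label{prop:Conv}
Let $d = \dim R$. If $R$ is not regular, then $H^{d+1}(R,\F_p(r)) \neq 0$ for
$r = d+1$ or for $r = d+p$.
\end{prop}
\begin{proof}
Let $E \subset H^*(\ov{M}^*)$ be the image of $H^*(R,\F_p(*))$ under the
multiplicative maps $\F_p(*) \to S^* \to M^*$. It is a subring. The Kummer class of
a unit $u$ maps to $\pm du/u$ in $H^1(G^1)$ (see \cite[\S~7.6]{BL}). Taking
$u \in 1 + \fm$, we see that $\fn \subset E$.

We claim that $\lambda \in E$. Apply \S~\ref{sec:Reg} to $\Spec \Z$, for which
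$w = p$. By Lemma~\ref{lem:sigma}, the map
$\Tr \circ \gamma_1\delta\alpha = \Tr \circ\, \epsilon\sigma$ is injective on
$H^1(M^p(\Z)) = \F_p\lambda$. So $\alpha$ is injective on this group. By
\eqref{eqn:alpha}, the class $\lambda$ therefore lifts to $H^1(S^p(\Z))$. The
obstruction to lifting it further to $H^1(R,\F_p(p))$ lies in
$H^2(R,\F_p(1)) = H^2_{\rm fppf}(R,\mu_p)$. This group vanishes since $R$ is
strictly Henselian, which proves the claim.

Suppose that $\dim \fn \ge d+1$. A product of $d+1$ independent elements of $\fn$ is
non-zero in \eqref{eqn:Gbar}. It gives a non-zero element of $E$ of weight and
degree $d+1$.

Suppose that $\dim \fn \le d$. As $R$ is not regular, we must have $\dim \fn = d$ and
$p \notin \fm^2$. By \eqref{eqn:cot}, the map $L_R \otimes k \to L_k$ is then zero.
So the map induced by $R \to k$ on $\ov{G}^*$ is zero in positive weights and
bijective in weight zero. By naturality, $\partial$ vanishes on the part $\Gamma'$
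of $\Gamma$ of weight $p$ and degree zero.

By \eqref{eqn:Gbar}, we have $H^d(\ov{G}^{d+p}) = \bigwedge^d\fn \otimes \Gamma'$.
So $\partial$ vanishes on this group too. Hence the boundary map
\[
{\bigwedge}^d \fn = H^d(\ov{G}^d) \to H^{d+1}(\ov{M}^{d+p})
\]
is injective. For a basis $x_1, \ldots, x_d$ of $\fn$, it sends $x_1 \cdots x_d$ to
$\pm x_1 \cdots x_d\lambda$. This is a non-zero element of $E$ of weight $d+p$ and
degree $d+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main-2}(2)]
Let $r$ be $d+1$ or $d+p$. Then $\Lambda(d-r) = j_!\mu^{\otimes (d-r)}$. By the
hypothesis and \eqref{eqn:Dgen}, $\Lambda(r)$ lies in the image of $j_*$. Hence the
{\'e}tale comparison map in weight $r$ is an isomorphism modulo $p^m$ on every
{\'e}tale $U$-scheme. It is then also an isomorphism modulo $p$.

Let $R$ be the strict Henselization of $U$ at a closed point of $U_s$. Passing to
the colimit, we get
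\[
H^{d+1}(R,\F_p(r)) \cong H^{d+1}_\et(R[1/p],\mu_p^{\otimes r}).
\]
The ring $R[1/p]$ is a filtered colimit of algebras of finite type and of dimension
at most $d-1$ over the fraction field of $\Z_{(p)}^{sh}$. This field has
cohomological dimension one. So the right side is zero, by Artin's vanishing theorem
\cite[XIV]{SGA4}. Proposition~\ref{prop:Conv} now shows that $R$ is regular. Thus
$U$ is regular at all closed points of $U_s$, and hence at all points of $U_s$.
\end{proof}

\end{document}
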